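\documentclass[10pt]{amsart}

\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Smooth models and discrete spectrum]{Smooth models for odometers and other systems with discrete spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every odometer is measurably isomorphic to an area-preserving real-analytic diffeomorphism of the two-torus, which can be taken minimal and uniquely ergodic. This solves the smooth realization problem for adding machines, posed by Fayad and Katok. The same conclusion holds for every irrational rotation of the circle, including the Diophantine ones. More generally, every aperiodic ergodic transformation or flow with discrete spectrum of finite rank has a real-analytic model on a torus, and a smooth model on every compact connected manifold of large enough dimension. For odometers, dimension three is enough.
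\end{abstract}
\maketitle

\setcounter{section}{-1}

\section{Introduction}

Let $T$ be an ergodic transformation of a non-atomic standard probability space. A \emph{smooth model} for $T$ is a $C^\infty$-diffeomorphism $f$ of a compact manifold $M$, preserving a probability measure $\mu$ with smooth positive density, such that $(M,\mu,f)$ is measurably isomorphic to $T$. The following question goes back to von Neumann \cite{vN}.

\medskip
{\bf Question:} Which transformations have smooth models, and on which manifolds?
\medskip

Finite entropy is necessary \cite{Ku}. It is also sufficient if one only asks for an area-preserving homeomorphism of the two-torus \cite{LT}. For diffeomorphisms the question is difficult even for transformations with discrete spectrum, that is, for ergodic translations of compact abelian groups. The basic example is an \emph{odometer}, or adding machine, which is the map $x\mapsto x+1$ on an infinite inverse limit of finite cyclic groups. Odometers often occur in smooth dynamics on invariant Cantor sets, but this does not give a smooth model.

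\medskip
{\bf Question A:} Does an odometer have a smooth model?
\medskip

This is part of Problem 7.10 in the survey of Fayad and Katok \cite{FK}. It also matters in the work of Foreman and Weiss \cite{FW}, who pass from odometer-based systems to circular systems because no smooth model was known for any transformation with an odometer factor.

An irrational rotation of the circle is its own smooth model, and the interest lies in models of higher dimension. Anosov and Katok \cite{AK} constructed such models for certain Liouville rotations, and for certain translations of tori of any finite or infinite dimension. Fayad, Saprykina and Windsor \cite{FSW} obtained all Liouville rotations, and Benhenda \cite{Be} obtained translations of tori with one prescribed Liouville coordinate. Real-analytic versions for some Liouville parameters are due to Banerjee \cite{Ba} and Banerjee--Kunde \cite{BK}. These results leave the following question, for which see \cite[Section 7]{FK} and \cite{FSW}.

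\medskip
{\bf Question B:} Does a Diophantine rotation of the circle have a smooth model of dimension greater than one?
\medskip

We know of no earlier answer to either question. Both have a positive answer, in the lowest possible dimension and in the real-analytic category.

\begin{theorem}[Special case of Theorem \ref{thm:torus}]
Let $T$ be any odometer or any irrational rotation of the circle. Then $T$ is measurably isomorphic to a real-analytic diffeomorphism of $\T^2$ that preserves Lebesgue measure and is minimal and uniquely ergodic.
\end{theorem}

The general result covers transformations and flows whose group of eigenvalues $\Gamma$ has finite rank, where the \emph{rank} is $\dim_\Q(\Gamma\otimes\Q)$. No arithmetic condition is imposed on the eigenvalues. If analyticity and minimality are dropped, the topology of the manifold plays no role.

\begin{theorem}[see Theorem \ref{thm:manifold}]
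An aperiodic ergodic transformation with discrete spectrum of finite rank $r$ has a smooth model on every compact connected manifold of dimension at least $r+3$. In particular, every odometer has a smooth model on every compact connected manifold of dimension at least three.
\end{theorem}

The proofs use approximation by conjugation. In its classical form \cite{AK,FH}, this method takes a limit of maps $H_n\circ R_{\theta_n}\circ H_n^{-1}$, where $R$ is a circle action. The eigenvalues of these maps are the multiples of $\theta_n$. They move at every step, and the speed at which they must converge is the source of the Liouville conditions above.

Our starting point is an idea of Deeley, Putnam and Strung \cite[Theorem 3.1]{DPS}. They conjugate $R_\theta\circ\beta$ in place of $R_\theta$. Here $\beta$ has finite order, and the circle action commutes with $\beta$ and is free on the quotient by $\beta$. The circle supplies the small perturbations, while $\beta$ carries information that survives in the limit. For them this information is the induced map on $K$-theory. We use $\beta$ to carry eigenvalues. Because the circle is transverse to $\beta$, a conjugation can make chosen eigenfunctions of $\beta$ almost constant along the circles. They then survive the perturbation with exactly the same eigenvalues. To accumulate infinitely many eigenvalues, we take $R_\theta\circ\beta$ as the next $\beta$ and choose a new circle transverse to it. Finite order can be replaced by the condition that $\beta$ lies in a proper subtorus, and this is what allows Diophantine eigenvalues.

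Two further ideas are borrowed. Approximating discontinuous shears by entire ones is the technique of \cite{Ba,BK}. The use of compactly supported fields tangent to a fibration, in order to reach arbitrary manifolds, goes back to the construction of ergodic flows in \cite{AK,An}.

\section{Background}

\subsection{Actions with discrete spectrum}

Let $\T=\R/\Z$, and write $|x|$ for the distance from $x$ to $0$ in a torus or in $\R$. Integrals over compact groups are with respect to Haar probability measure. Transformations and flows will be treated together, so $A$ denotes either $\Z$ or $\R$, and $\widehat A$ denotes $\T$ or $\R$, respectively.

An element $\gamma\in\widehat A$ is an \emph{eigenvalue} of a measure-preserving action $(f^a)_{a\in A}$ if there is a non-zero $e\in L^2$ with $e\circ f^a=\exp(2\pi i a\gamma)e$ for all $a\in A$. The action has \emph{discrete spectrum} if its eigenfunctions span a dense subspace of $L^2$.

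\begin{theorem}[\cite{vN,HvN}]\label{thm:HvN}
The eigenvalues of an ergodic action of $A$ on a standard probability space form a countable subgroup of $\widehat A$. Two ergodic actions with discrete spectrum and the same eigenvalues are measurably isomorphic.
\end{theorem}

An ergodic action with discrete spectrum is aperiodic exactly when its group of eigenvalues is dense. From now on, $\Gamma$ is a countable dense subgroup of $\widehat A$.

For a subgroup $\Lambda\subseteq\Gamma$, let $\widehat\Lambda$ be the compact dual of the discrete group $\Lambda$, and let $\chi_\gamma\in C(\widehat\Lambda)$ be the character given by $\gamma\in\Lambda$. If $\Lambda\subseteq\Lambda'$, we regard $C(\widehat\Lambda)$ as a subalgebra of $C(\widehat{\Lambda'})$ by means of the restriction map $\widehat{\Lambda'}\to\widehat\Lambda$.

Call a finitely generated subgroup $\Lambda\subseteq\Gamma$ \emph{admissible} if either $\Lambda$ is dense in $\widehat A$, or no finitely generated subgroup of $\Gamma$ is dense in $\widehat A$. Admissible subgroups exist, and a finitely generated subgroup of $\Gamma$ containing an admissible one is admissible.

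\begin{lemma}\label{lem:small}
Let $\Lambda$ be admissible and $\gamma\in\Gamma$. Then there are arbitrarily small non-zero $\delta\in\Gamma$ such that $\gamma\in\Lambda+\Z\delta$.
\end{lemma}
\begin{proof}
If $\Lambda$ is dense, take a small non-zero $\delta\in\gamma+\Lambda$. Otherwise, take a small non-zero $\gamma'\in\Gamma$. The group generated by $\gamma$ and $\gamma'$ is not dense. It is therefore discrete and cyclic, with a generator $\delta$ satisfying $0<|\delta|\le|\gamma'|$.
\end{proof}

\subsection{Translations of tori}

For $w\in\Gamma^k$, let $R_w$ be the action $R_w^a(x)=x+aw$ of $A$ on $\T^k$. Put
\[
\Lambda(w)=\{m\cdot w\mid m\in\Z^k\}\subseteq\Gamma,
\qquad
K(w)=\overline{\{aw\mid a\in A\}}\subseteq\T^k .
\]
The annihilator of $K(w)$ is $\{m\in\Z^k\mid m\cdot w=0\}$. We can therefore identify $K(w)$ with $\widehat{\Lambda(w)}$, in such a way that $\chi_{m\cdot w}(y)=\exp(2\pi i\,m\cdot y)$. For $\delta\in\Gamma$ we have $K(w,\delta)\subseteq K(w)\times\T$, and the projection $K(w,\delta)\to K(w)$ is dual to the inclusion $\Lambda(w)\subseteq\Lambda(w)+\Z\delta$.

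\begin{lemma}\label{lem:round}
Fix $w\in\Gamma^k$, and let $\delta\to0$ through non-zero elements of $\Gamma$.
\begin{enumerate}
\item The Haar measure of $K(w,\delta)$ converges weakly to that of $K(w)\times\T$.
\item There are Borel $K(w,\delta)$-equivariant maps $r_\delta:K(w)\times\T\to K(w,\delta)$ such that $\sup_x|r_\delta(x)-x|\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $(m,j)\in\Z^k\times\Z$ gives a non-trivial character of $K(w)\times\T$. Then $m\cdot w\ne0$, or else $m\cdot w=0$ and $j\neq0$. In both cases $m\cdot w+j\delta\neq0$ for all small non-zero $\delta$, so the character has integral zero over $K(w,\delta)$. This proves (1).

Let $\eta>0$. By (1), for small $\delta$ the closed $\eta$-ball about $0$ in $K(w)\times\T$ maps onto the quotient by $K(w,\delta)$. A continuous surjection of compact metric spaces has a Borel section. If $\sigma$ is such a section, put $r_\delta(x)=x-\sigma(x+K(w,\delta))$.
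\end{proof}

\subsection{Volume-preserving maps}

\begin{lemma}\label{lem:continuity}
Let $\mu$ be a finite Borel measure on a compact metric space. Suppose that $h_n$ and $h$ are $\mu$-preserving Borel maps and that $h_n\to h$ almost everywhere. Then $F\circ h_n\to F\circ h$ in $L^1(\mu)$ for every $F\in L^1(\mu)$.
\end{lemma}
\begin{proof}
This is clear for continuous $F$. Such functions are dense, and composition with each of the maps is an isometry of $L^1(\mu)$.
\end{proof}

The following known results are needed only in Section \ref{sec:manifold}.

\begin{theorem}\label{thm:volume}
\leavevmode
\begin{enumerate}
\item \textup{(\cite{Mo})} If two volume forms on a connected oriented manifold without boundary differ by a compactly supported form of integral zero, then a compactly supported diffeomorphism carries one to the other.
\item \textup{(\cite{AK,BG})} Every Lebesgue measure-preserving automorphism of a bounded open box in $\R^n$, $n\ge2$, is a limit in measure of compactly supported volume-preserving $C^\infty$-diffeomorphisms.
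\item \textup{(\cite{Sch})} An open subset of $\R^n$ has a smooth volume-preserving embedding into any connected $n$-manifold with a volume form of at least the same total volume.
\end{enumerate}
\end{theorem}

\section{A criterion for existence}\label{sec:criterion}

Both of our constructions end with the same limiting argument, which we give first. Let $M$ be a compact manifold with a smooth positive probability measure $\mu$. Let $\mathcal X$ be a complete metric space whose points are continuous $\mu$-preserving actions of $A$ on $M$. We assume that convergence in $\mathcal X$ implies uniform convergence on compact subsets of $A\times M$.

\begin{definition}
A \emph{stage} is a quadruple $(f,W,\Lambda,\Phi)$, where $f\in\mathcal X$, the set $W\subseteq M$ is Borel and $f$-invariant, $\Lambda\subseteq\Gamma$ is admissible, and $\Phi:W\to\widehat\Lambda$ is a Borel map with
\[
\chi_\gamma(\Phi(f^ax))=\exp(2\pi ia\gamma)\,\chi_\gamma(\Phi(x))
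\qquad(\gamma\in\Lambda,\ a\in A,\ x\in W).
\]
For $p\in C(\widehat\Lambda)$, we write $p[\Phi]$ for the function equal to $p\circ\Phi$ on $W$ and to zero elsewhere.
\end{definition}

The action in a stage need not be ergodic. The map $\Phi$ selects one eigenfunction for each element of $\Lambda$.

\begin{definition}\label{def:improvable}
A non-empty family $\mathcal S$ of stages is \emph{improvable} if the following holds. Let $(f,W,\Lambda,\Phi)\in\mathcal S$ and $\eps>0$, and let $P\subseteq C(\widehat\Lambda)$ and $\mathcal U\subseteq C(M)$ be finite sets of functions bounded by one. Then for every sufficiently small non-zero $\delta\in\Gamma$ there is $(f',W',\Lambda',\Phi')\in\mathcal S$ with $\Lambda'=\Lambda+\Z\delta$ such that
\begin{enumerate}
\item[(S1)] the distance from $f'$ to $f$ is less than $\eps$;
\item[(S2)] $\mu(W')>1-\eps$;
\item[(S3)] $\int_W|p[\Phi']-p[\Phi]|\,d\mu<\eps$ for each $p\in P$;
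\item[(S4)] for each $u\in\mathcal U$ there is $p_u\in C(\widehat{\Lambda'})$, bounded by one, with $\int_W|u-p_u[\Phi']|\,d\mu<\eps$.
\end{enumerate}
The family is \emph{uniformly improvable} if we can also arrange that
\begin{enumerate}
\item[(S5)] for each $u\in\mathcal U$, some finite-time ergodic average of $u$ under $f'$ is at uniform distance less than $\eps$ from $\int u\,d\mu$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:criterion}
If there is an improvable family of stages, then $\mathcal X$ contains an ergodic action with discrete spectrum whose group of eigenvalues is $\Gamma$. If the family is uniformly improvable, this action can be taken minimal and uniquely ergodic.
\end{proposition}
\begin{proof}
Enumerate $\Gamma$ as $\gamma_0,\gamma_1,\ldots$, and let $u_0,u_1,\ldots$ be dense in the unit ball of $C(M)$. We choose stages $(f_n,W_n,\Lambda_n,\Phi_n)$ and nested closed balls $B_n\subseteq\mathcal X$ with centre $f_n$ and radius $\eps_n\le2^{-n}$. The first stage is arbitrary. Given the $n$th stage and ball, apply Definition \ref{def:improvable} with
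\[
\eps=\eps_n,\qquad
\mathcal U=\{u_0,\ldots,u_n\},\qquad
P=P_n:=\{\chi_{\gamma_j}\mid j<n\}\cup\{p_{j,m}\mid j\le m<n\},
\]
where $p_{j,m}$ is the function given by (S4) for $u_j$ at step $m$. By Lemma \ref{lem:small}, we can choose $\delta$ so that $\gamma_n\in\Lambda_{n+1}$. By (S1), we can then choose $B_{n+1}\subseteq B_n$. Condition (S5) is open, so in the uniform case we also require it to hold throughout $B_{n+1}$. Let $f=\lim f_n$.

For $n\ge1$ we have $\mu(M\setminus W_n)<2^{1-n}$. Hence, for $p\in P_n$ and $j\le n$,
\[
\|p[\Phi_{n+1}]-p[\Phi_n]\|_1\le3\cdot2^{-n},
\qquad
\|u_j-p_{j,n}[\Phi_{n+1}]\|_1\le5\cdot2^{-n}.
\]
Thus $Lp:=\lim_np[\Phi_n]$ exists in $L^1$ for every $p\in\bigcup_nP_n$, and
\begin{equation}\label{eq:generate}
\|u_j-Lp_{j,n}\|_1\le8\cdot2^{-n}.
\end{equation}

Put $e_\gamma=L\chi_\gamma$. Since $\mu(W_n)\to1$, we have $|e_\gamma|=1$ almost everywhere. For large $n$, the function $\chi_\gamma[\Phi_n]$ is an eigenfunction of $f_n$ with eigenvalue $\gamma$. By Lemma \ref{lem:continuity}, $e_\gamma$ is an eigenfunction of $f$ with eigenvalue $\gamma$.

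Let $E$ be the closed span of the $e_\gamma$ in $L^2(\mu)$. Each $p\in\bigcup_nP_n$ is a uniform limit of finite sums $\sum c_\gamma\chi_\gamma$, and
\[
\Big\|Lp-\sum c_\gamma e_\gamma\Big\|_\infty\le\Big\|p-\sum c_\gamma\chi_\gamma\Big\|_\infty .
\]
Hence $Lp\in E$. The functions in \eqref{eq:generate} are bounded by one, so $Lp_{j,n}\to u_j$ in $L^2$ as well. It follows that $E=L^2(\mu)$. The $e_\gamma$ therefore form an orthonormal basis of eigenfunctions with distinct eigenvalues. In particular, there are no other eigenvalues, and every invariant function is a multiple of $e_0=1$. This proves the first statement.

In the uniform case, let $\nu$ be an $f$-invariant probability measure. Since $f\in B_{n+1}$, we have $|\int u_j\,d\nu-\int u_j\,d\mu|<2^{-n}$ for all $n\geq j$. Thus $\nu=\mu$. Every non-empty closed invariant set supports an invariant measure, and $\mu$ has full support, so $f$ is minimal.
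\end{proof}

\section{The torus case}

\subsection{Statement and examples}

\begin{theorem}\label{thm:torus}
Let $A$ be $\Z$ or $\R$, and let $\Gamma$ be a countable dense subgroup of $\widehat A$. Suppose that every finitely generated subgroup of $\Gamma$ can be generated by fewer than $d$ elements. Then there is a real-analytic action of $A$ on $\T^d$ such that
\begin{enumerate}
\item it preserves Lebesgue measure, and is minimal and uniquely ergodic;
\item it has discrete spectrum, and its group of eigenvalues is $\Gamma$.
\end{enumerate}
\end{theorem}

By Theorem \ref{thm:HvN}, this action is a model for every ergodic action with discrete spectrum $\Gamma$. If $\Gamma$ has finite rank $r$, the hypothesis holds for all $d\ge r+2$, because finite subgroups of $\widehat A$ are cyclic. If $\Gamma$ is also torsion-free, it holds for all $d\ge r+1$.

\begin{example}
The eigenvalues of an odometer form an infinite subgroup of $\Q/\Z$. For the dyadic odometer this is $\Z[1/2]/\Z$. Finitely generated subgroups of $\Q/\Z$ are cyclic, so we can take $d=2$. This answers Question A. The dimension cannot be lowered, since a circle diffeomorphism preserving a smooth positive measure is conjugate to an isometry.
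\end{example}

\begin{example}
For the rotation by an irrational number $\alpha$ we have $\Gamma=\Z\alpha$, and again we can take $d=2$. This answers Question B. In the same way, every ergodic translation of $\T^r$ has a real-analytic model on $\T^d$ for every $d>r$.
\end{example}

\begin{example}
Let $A=\R$ and let $\Gamma$ be a non-cyclic subgroup of $\Q$. We obtain a minimal area-preserving real-analytic flow on $\T^2$ that is measurably isomorphic to the translation flow on the solenoid $\widehat\Gamma$. Its spectrum is discrete, and any two of its non-zero eigenvalues are commensurable. The spectral study of such flows on $\T^2$ began with Kolmogorov \cite{Ko}. See \cite{FKW,GP} for other unusual spectra that occur.
\end{example}

\subsection{Proof in the torus case}

Write $d=k+1$, with coordinates $(\theta,t)\in\T^k\times\T$. Subgroups of $\T^k$ act by translation in $\theta$. Let $\mathcal G$ be the group of biholomorphisms of $\C^d/\Z^d$ that preserve $\T^d$ and its Lebesgue measure. With locally uniform convergence of maps and their inverses, $\mathcal G$ is a completely metrizable topological group. It contains $GL_d(\Z)$, the real translations, and the shears
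\[
(\theta,t)\mapsto(\theta,t+\varphi(\theta))
\qquad\text{and}\qquad
S_\psi(\theta,t)=(\theta+\psi(t),t),
\]
where $\varphi$ and the coordinates of $\psi$ are real trigonometric polynomials. For Borel $\varphi$ and $\psi$, the same formulas define measure-preserving bijections of $\T^d$.

The next lemma provides the conjugation. Property (1) will preserve the old eigenfunctions, (2) will make the new ones span, and (3) will give unique ergodicity.

\begin{lemma}\label{lem:torusconj}
Let $K\subseteq\T^k$ be a closed subgroup, let $\Phi:\T^k\times\T\to K$ be Borel and $K$-equivariant, and put $\kappa(\theta)=\Phi(\theta,0)$. Let $P\subseteq C(K)$ and $\mathcal U\subseteq C(\T^d)$ be finite sets of functions bounded by one, and let $\eps>0$. Then there is $h\in\mathcal G$ commuting with $K$ such that
\begin{enumerate}
\item $\int|p(\Phi(h(\theta,t)))-p(\kappa(\theta))|\,d\theta\,dt<\eps$ for each $p\in P$;
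\item for each $u\in\mathcal U$ there is $q_u\in C(K\times\T)$, bounded by one, with
\[
\int|u(h(\theta,t))-q_u(\kappa(\theta),t)|\,d\theta\,dt<\eps;
\]
\item for each $u\in\mathcal U$ and every $\theta\in\T^k$,
\[
\Big|\int_K\int_\T u(h(\theta+y,t))\,dt\,dy-\int_{\T^d}u\Big|<\eps .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The map $x\mapsto x-(\Phi(x),0)$ is $K$-invariant. By Lusin's theorem on $\T^d/K$, there is a $K$-invariant compact set $C\subseteq\T^d$ of measure greater than $1-\eps/10$ on which this map, and hence $\Phi$, is continuous. Choose $\eta>0$ so that, for all $u\in\mathcal U$, $p\in P$ and $y\in K$,
\begin{align}
|u(x)-u(x')|&<\eps/10 &&\text{if }|x-x'|\le\eta,\label{eq:u}\\
|p(y+\Phi(x)-\Phi(x'))-p(y)|&<\eps/10 &&\text{if }x,x'\in C,\ |x-x'|\le2\eta.\label{eq:p}
\end{align}

Let $N=(n,n^2,\ldots,n^k)$ and define $\ell:\T\to\T^d$ by $\ell(t)=(Nt,t)$. Any given non-trivial character of $\T^d$ is non-trivial on $\ell(\T)$ for all large integers $n$. We can therefore fix $n$ so that $\ell(\T)$ is $\eta/2$-dense and
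\begin{equation}\label{eq:line}
\Big|\int_\T u(x+\ell(t))\,dt-\int_{\T^d}u\Big|<\eps/2
\qquad(x\in\T^d,\ u\in\mathcal U).
\end{equation}
For a Borel map $\varphi:\T^k\to\T$, set
\[
h_\varphi(\theta,t)=(\theta,0)+\ell(t+\varphi(\theta)).
\]
This is a shear followed by an element of $GL_d(\Z)$. It commutes with $K$ if $\varphi$ is $K$-invariant.

We first solve (1) and (2) with a Borel map. By the density of $\ell(\T)$, we can choose $\varphi(\theta)$, as a Borel function of $\theta-\kappa(\theta)$, so that
\[
e(\theta):=(\theta-\kappa(\theta),0)+\ell(\varphi(\theta))
\]
satisfies $|e(\theta)|\le\eta$. Both $\varphi$ and $e$ are $K$-invariant, and
\[
h_\varphi(\theta,t)=(\kappa(\theta),0)+e(\theta)+\ell(t).
\]
Since $h_\varphi$ preserves measure and $C$ is $K$-invariant, $e(\theta)+\ell(t)\in C$ outside a set of $(\theta,t)$ of measure less than $\eps/10$. By Fubini's theorem, there is $\theta_0$ such that $e(\theta_0)+\ell(t)\in C$ outside a set of $t$ of measure less than $\eps/10$. Define
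\[
\psi(t)=-\Phi(e(\theta_0)+\ell(t))\in K,\qquad h_*=h_\varphi\circ S_\psi .
\]
Then
\begin{align*}
h_*(\theta,t)&=(\kappa(\theta)+\psi(t),0)+e(\theta)+\ell(t),\\
\Phi(h_*(\theta,t))&=\kappa(\theta)+\Phi(e(\theta)+\ell(t))-\Phi(e(\theta_0)+\ell(t)).
\end{align*}
By \eqref{eq:p}, the integral in (1) for $h_*$ is at most $\eps/10+2(2\eps/10)=\eps/2$. By \eqref{eq:u}, $u(h_*(\theta,t))$ is within $\eps/10$ of $q(\kappa(\theta),t)$, where
\[
q(y,t)=u\big((y+\psi(t),0)+\ell(t)\big).
\]
The map $\kappa$ is equivariant, so it takes Lebesgue measure to Haar measure. Approximating $q$ in $L^1(K\times\T)$ by a continuous function $q_u$ bounded by one, we obtain (2) for $h_*$.

Now choose real trigonometric polynomials $\varphi_i$ and $\psi_j$ that converge almost everywhere to $\varphi$ and $\psi$ modulo integers. We take the $\varphi_i$ to be $K$-invariant by working on the torus $\T^k/K$. Then $h_{\varphi_i}\circ S_\psi\to h_*$ almost everywhere. By Lemma \ref{lem:continuity}, we can fix $i$ so that $h_{\varphi_i}\circ S_\psi$ satisfies (1) and (2). For this map, the double integral in (3) is
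\begin{multline*}
\int_\T\int_Ku\big((\theta+y+\psi(t),0)+\ell(t+\varphi_i(\theta))\big)\,dy\,dt\\
=\int_K\int_\T u\big((\theta+y,0)+\ell(t)\big)\,dt\,dy .
\end{multline*}
By \eqref{eq:line}, this is within $\eps/2$ of $\int u$ for every $\theta$.

Finally, $h_{\varphi_i}$ is uniformly continuous on $\T^d$. So, for almost every $t$, we have $h_{\varphi_i}(S_{\psi_j}(\theta,t))\to h_{\varphi_i}(S_\psi(\theta,t))$ uniformly in $\theta$. By Lemma \ref{lem:continuity} and dominated convergence, $h=h_{\varphi_i}\circ S_{\psi_j}$ satisfies (1)--(3) for large $j$. It belongs to $\mathcal G$ and commutes with $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
If $A=\Z$, let $\mathcal X=\mathcal G$ with a complete metric. If $A=\R$, let $\mathcal X$ be the space of flows of divergence-free real vector fields on $\T^d$ that extend holomorphically to $\C^d/\Z^d$. We give it a complete metric for locally uniform convergence of the extensions. In both cases, conjugation by an element of $\mathcal G$ is a continuous map of $\mathcal X$.

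Let $\mathcal S$ consist of the stages of the form
\[
(H\circ R_v\circ H^{-1},\ \T^d,\ \Lambda(v),\ \Phi),
\]
where $H\in\mathcal G$, $v\in\Gamma^d$, and $\Phi\circ H:\T^d\to K(v)$ is $K(v)$-equivariant. This family is non-empty. Indeed, we can take $H=\id$, let the coordinates of $v$ generate an admissible subgroup, and obtain $\Phi$ from a Borel section of $\T^d\to\T^d/K(v)$. By Proposition \ref{prop:criterion}, it suffices to show that $\mathcal S$ is uniformly improvable. Fix a stage as above, with action $f$, and fix $\eps$, $P$ and $\mathcal U$.

We begin by finding a transverse circle. Put the kernel of $\Z^d\to\Lambda(v)$, $m\mapsto m\cdot v$, into Smith normal form. Since $\Lambda(v)$ can be generated by fewer than $d$ elements, one of the invariant factors is $1$. The kernel thus contains a primitive vector, which is the last row of some $B\in GL_d(\Z)$. After replacing $v$ by $Bv$ and $H$ by $H\circ B^{-1}$, we have $v=(w,0)$ with $w\in\Gamma^k$. Put $K=K(w)$. Translation in $t$ now commutes with $K$ and acts freely on $\T^d/K$.

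Apply Lemma \ref{lem:torusconj} to $\Phi\circ H$, the set $P$, the functions $u\circ H$ for $u\in\mathcal U$, and $\eps/2$. This gives $\kappa$, $h$ and functions $q_u$, none of which depend on $\delta$. For non-zero $\delta\in\Gamma$, define
\[
H'=H\circ h,\qquad
f'=H'\circ R_{(w,\delta)}\circ H'^{-1},\qquad
\Phi'(H'(\theta,t))=r_\delta(\kappa(\theta),t),
\]
with $r_\delta$ as in Lemma \ref{lem:round}. The map $(\theta,t)\mapsto(\kappa(\theta),t)$ is $(K\times\T)$-equivariant, so $\Phi'\circ H'$ is $K(w,\delta)$-equivariant. We have thus defined a stage in $\mathcal S$ with group $\Lambda(v)+\Z\delta$.

Let $\delta\to0$. Since $h$ commutes with $K$, it commutes with $R_{(w,0)}$. Hence $f'\to f$, which gives (S1). Condition (S2) is trivial. The maps $r_\delta$ tend uniformly to the identity. So part (1) of Lemma \ref{lem:torusconj} gives (S3), and part (2) gives (S4), with $p_u$ the restriction of $q_u$ to $K(w,\delta)$.

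For fixed $\delta$, the ergodic averages of $u\circ H'$ under $R_{(w,\delta)}$ converge uniformly to
\[
x\mapsto\int_{K(w,\delta)}u(H'(x+y))\,dy .
\]
The translates of $u\circ H'$ form a compact set of continuous functions. By Lemma \ref{lem:round}(1), as $\delta\to0$ the displayed function converges uniformly to the corresponding average over $K\times\T$. Part (3) of Lemma \ref{lem:torusconj} now gives (S5).
\end{proof}

\section{Generalization to arbitrary manifolds}\label{sec:manifold}

\subsection{Statement of the result}

\begin{theorem}\label{thm:manifold}
Let $A$ be $\Z$ or $\R$, and let $\Gamma$ be a countable dense subgroup of $\widehat A$ of finite rank $r$. Let $M$ be a compact connected smooth manifold of dimension $d$, possibly with boundary, and let $\mu$ be a smooth positive probability measure on $M$. Suppose that $d\ge r+3$ if $A=\Z$, and that $d\ge r+2$ if $A=\R$. Then there is a $\mu$-preserving ergodic $C^\infty$-action of $A$ on $M$ with discrete spectrum whose group of eigenvalues is $\Gamma$.
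\end{theorem}

There need not be any circle action on $M$. We work instead with a torus action on an open set of full measure, and slow the translations down to the identity near the edge of this set. The difficulty is that the slowed region has the wrong eigenvalues. At each step, most of it must be absorbed into the region with the right ones.

Put $k=d-2\ge1$ and $\Sigma=\T\times(0,1)$. Let
\[
U=\T^{k+1}\times(0,1)=\T^k\times\Sigma,
\]
with coordinates $(\theta,t,z)$ and Lebesgue measure.

\subsection{Three lemmas on volume-preserving maps}

\begin{lemma}\label{lem:embed}
There is a smooth measure-preserving embedding of $U$ onto an open subset of full measure in the interior of $M$.
\end{lemma}
\begin{proof}
Polar coordinates identify $\T\times(0,\infty)$ with the punctured plane, preserving area. It follows that if $\Omega\subseteq\R^j$ is bounded and open, then $\T\times\Omega$ has a volume-preserving embedding onto a bounded open subset of $\R^{j+1}$. By induction, $U$ is identified with an open subset of $\R^d$ of volume one.

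The interior of $M$ has a connected orientable open subset of full measure. For instance, take the open top-dimensional simplices of a smooth triangulation, together with the open faces dual to a spanning tree of the dual graph. Now apply Theorem \ref{thm:volume}(3).
\end{proof}

We identify $U$ with its image. The next lemma finds new circles in $\Sigma$, most of which cross the slowed region in exactly the same way.

\begin{lemma}\label{lem:band}
Let $b\in C_c^\infty((0,1))$ be equal to one on a compact interval $J$ of positive length, and regard $b$ as a function on $\Sigma$. Given $\eps>0$, there are an area-preserving diffeomorphism $g$ of $\Sigma$, a compact interval $J'\subseteq(0,1)$ and a closed arc $I\subsetneq\T$, both of positive length, such that
\begin{enumerate}
\item $J'$ has length greater than $1-\eps$;
\item on $\T\times J'$, the function $b\circ g$ depends only on $t$;
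\item $g(I\times J')\subseteq\T\times J$, and $(\T\times J)\setminus g(I\times J')$ has area less than $\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a compact interval $J^+\subseteq(0,1)$ containing $\supp b$, and disjoint closed arcs $C_1,C_2\subseteq\T$ with $C_1$ of length greater than $1-\eps$. Take a smooth compact annulus $\mathcal B\subseteq\Sigma$ that winds once around $\Sigma$ and consists of four consecutive pieces:
\begin{enumerate}
\item[(I)] the strip $C_1\times J^+$, traversed upwards;
\item[(II)] a turn lying above $\T\times J^+$;
\item[(III)] the strip $C_2\times J^+$, traversed downwards;
\item[(IV)] a turn lying below $\T\times J^+$.
\end{enumerate}
We let both strips continue straight until they are close to the ends of $\Sigma$ before turning. Then $\mathcal B$ has area $\lambda>1-\eps$. Let $\lambda_0$ be the area of the lower component of $\Sigma\setminus\mathcal B$, and put $J'=[\lambda_0,\lambda_0+\lambda]$. Cut $\T$ into consecutive arcs $I_1,\ldots,I_4$ so that $I_j\times J'$ has the same area as the $j$th piece.

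Choose a compactly supported diffeomorphism $g_0$ of $\Sigma$ that maps $I_j\times J'$ onto the $j$th piece. Near $I_1\times J'$ and $I_3\times J'$, we take it to be an area-preserving affine map that exchanges the horizontal and vertical directions.

It remains to correct the Jacobian $\rho$ of $g_0$. For an endpoint $z_0$ of $J'$, the map
\[
(t,z)\mapsto\Big(t,\ z_0+\int_{z_0}^z\rho(t,s)\,ds\Big)
\]
has Jacobian $\rho$ near the circle $\T\times\{z_0\}$. It fixes this circle and is the identity for $t$ near $I_1\cup I_3$. Extend its germ to a diffeomorphism with these last two properties, supported close to the circle, and precompose $g_0$ with the inverse. After doing so at both endpoints, $g_0$ preserves area near
\[
(\T\times\partial J')\cup\big((I_1\cup I_3)\times J'\big)
\]
and near the ends of $\Sigma$. The complement of the displayed set has four components. By construction, each has the same area as its image. Applying Theorem \ref{thm:volume}(1) in each component gives an area-preserving $g$ that agrees with $g_0$ on the displayed set and maps each component onto the same set as $g_0$ does.

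The function $b\circ g$ depends only on $t$ on $(I_1\cup I_3)\times J'$, and it vanishes on $(I_2\cup I_4)\times J'$. This gives (2). For (3), let $I\subseteq I_1$ be the arc with $g(I\times J')=C_1\times J$.
\end{proof}

We also need a compactly supported counterpart of Lemma \ref{lem:torusconj}.

\begin{lemma}\label{lem:boxconj}
Let $D=\T^k\times I\times J'$, with $I$ and $J'$ as above. Let $K\subseteq\T^k$ be a closed subgroup and let $\Phi:D\to K$ be Borel and $K$-equivariant. Let $P\subseteq C(K)$ and $\mathcal U\subseteq C(D)$ be finite sets of functions bounded by one, and let $\eps>0$. Then there are a Borel $K$-equivariant map $\kappa:\T^k\to K$ and a volume-preserving diffeomorphism $h$ of $D$, commuting with $K$ and equal to the identity near $\partial D$, such that
\begin{enumerate}
\item $\int_D|p(\Phi(h(\theta,t,z)))-p(\kappa(\theta))|<\eps$ for each $p\in P$;
\item for each $u\in\mathcal U$ there is $q_u\in C(K\times\T)$, bounded by one, with
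\[
\int_D|u(h(\theta,t,z))-q_u(\kappa(\theta),t)|<\eps .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The quotient $\T^k/K$ is a torus $\T^l$, where $l\ge0$. A linear right inverse to the induced map $\R^k\to\R^l$ identifies $\T^k$ with $K\times[0,1)^l$. This identification is equivariant and measure-preserving, and is a diffeomorphism over $(0,1)^l$. Let $\kappa$ be the $K$-coordinate. Up to a null set, $D=K\times Y$, where
\[
Y=(0,1)^l\times\operatorname{int}I\times\operatorname{int}J'
\]
is an open box of dimension at least two. In these coordinates, $\Phi(y,\xi)=y+c(\xi)$ for a Borel map $c:Y\to K$.

Choose a finite Borel partition $\{E_j\}$ of $Y$ and points $\xi_j\in E_j$ such that
\[
|p(y+c(\xi)-c(\xi_j))-p(y)|<\eps/10,\qquad|u(y,\xi)-u(y,\xi_j)|<\eps/10
\]
for all $\xi\in E_j$, $y\in K$, $p\in P$ and $u\in\mathcal U$. Cut $I$ into subarcs $I^{(j)}$ so that the slab $\{t\in I^{(j)}\}\subseteq Y$ has the same measure as $E_j$. Some measure-preserving automorphism of $Y$ carries each slab to the corresponding $E_j$, modulo null sets. By Theorem \ref{thm:volume}(2) and Lemma \ref{lem:continuity}, a compactly supported volume-preserving diffeomorphism $\bar h$ of $Y$ does the same outside a set of measure less than $\eps/10$. The map $\id_K\times\bar h$ extends by the identity to a diffeomorphism of $D$.

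Put $\psi(t)=-c(\xi_j)$ for $t\in I^{(j)}$, and let $h_*$ be the shear $(\theta,t,z)\mapsto(\theta+\psi(t),t,z)$ followed by $\id_K\times\bar h$. For $\xi$ in the $j$th slab,
\[
h_*(y,\xi)=(y-c(\xi_j),\bar h(\xi)).
\]
Whenever $\bar h(\xi)\in E_j$, the value $p(\Phi(h_*(y,\xi)))$ is within $\eps/10$ of $p(y)$. Likewise, $u(h_*(y,\xi))$ is within $\eps/10$ of $u(y-c(\xi_j),\xi_j)$, which depends only on $(y,t)$. Approximating this last function in $L^1(K\times I)$ by a function $q_u\in C(K\times\T)$ bounded by one, we obtain (1) and (2) for $h_*$.

Finally, approximate $\psi$ almost everywhere, modulo $\Z^k$, by smooth compactly supported maps $\operatorname{int}(I\times J')\to\R^k$. The corresponding shears in $\theta$ preserve volume, commute with $K$, and are the identity near $\partial D$. Lemma \ref{lem:continuity} completes the proof.
\end{proof}

\subsection{Proof in the general case}

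\begin{proof}[Proof of Theorem \ref{thm:manifold}]
If $A=\Z$, let $\mathcal X$ be the group of $\mu$-preserving $C^\infty$-diffeomorphisms of $M$. If $A=\R$, let $\mathcal X$ be the space of smooth divergence-free vector fields vanishing on $\partial M$, identified with their flows. In both cases we use a complete metric for the $C^\infty$-topology. Compactly supported actions on $U$ are extended to $M$ by the identity.

Let $\widetilde\Gamma\subseteq\R$ be the preimage of $\Gamma$ if $A=\Z$, and $\Gamma$ itself if $A=\R$. The assumption on $d$ says that $\widetilde\Gamma$ has rank at most $k$. For a vector $v$ with coordinates in $\widetilde\Gamma$, we define $\Lambda(v)$ and $K(v)$ using the images of these coordinates in $\Gamma$. Small elements of $\Gamma$ are identified with their small lifts.

Let $v\in\widetilde\Gamma^{k+1}$, and let $b\in C_c^\infty((0,1))$ be non-negative and equal to one on a compact interval $J$ of positive length. Define an action on $U=\T^{k+1}\times(0,1)$ by
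\[
F_{b,v}^a(x,z)=(x+a\,b(z)v,\ z).
\]
Let $\mathcal S$ consist of the stages of the form
\[
(H\circ F_{b,v}\circ H^{-1},\ H(\T^{k+1}\times J),\ \Lambda(v),\ \Phi),
\]
where $H$ is a measure-preserving diffeomorphism of $U$ and $\Phi\circ H$ is $K(v)$-equivariant. We do not require $H$ to extend to $M$, since the conjugated action has compact support in $U$ in any case. As in the torus case, $\mathcal S$ is non-empty. By Proposition \ref{prop:criterion}, it suffices to show that it is improvable. Fix a stage $(f,W,\Lambda,\Phi)$ as above, and fix $\eps$, $P$ and $\mathcal U$.

\smallskip
{\bf Step 1: New coordinates for $f$.}
The $k+1$ coordinates of $v$ satisfy a primitive integer relation in $\R$. After a change of coordinates in $GL_{k+1}(\Z)$, we may assume that $v=(w,0)$ with $w\in\widetilde\Gamma^k$. Put $K=K(w)$.

Apply Lemma \ref{lem:band} with $\eps/4$ to obtain $g$, $I$ and $J'$. Set
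\[
\tilde b=b\circ g,\qquad H_0=H\circ(\id_{\T^k}\times g),\qquad D=\T^k\times I\times J' .
\]
Then $H_0(D)\subseteq W$ and $\mu(W\setminus H_0(D))<\eps/4$. Moreover, $H_0^{-1}\circ f^a\circ H_0$ is the time-$a$ map of the vector field
\[
V=\tilde b(t,z)\,w\cdot\partial_\theta .
\]

Apply Lemma \ref{lem:boxconj} to $\Phi\circ H_0$, the set $P$, the functions $u\circ H_0$ for $u\in\mathcal U$, and $\eps/4$. This gives $\kappa$, $h$ and functions $q_u$. Extend $h$ to $U$ by the identity and put $H_1=H_0\circ h$. For $a\in A$, the time-$a$ map of $V$ preserves $D$ and acts on it as translation by $aw\in K$. It therefore commutes with $h$. So $H_1^{-1}\circ f^a\circ H_1$ is again the time-$a$ map of $V$, for every $a\in A$.

\smallskip
{\bf Step 2: The perturbation.}
Let $\bar b(z)=\int_\T\tilde b(t,z)\,dt$. By Lemma \ref{lem:band}, $\bar b$ is equal to a constant $c_0>0$ on $J'$. Let $Z\subseteq(0,1)$ be the projection of $\supp\tilde b$, which is compact and contains $J'$. Choose a non-negative $\zeta\in C_c^\infty((0,1))$ that vanishes on $J'$ and is positive on $Z\setminus J'$. Choose $\omega\in C^\infty(\T)$ that vanishes on $I$ and has integral one.

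For small non-zero $\delta\in\Gamma$, put
\[
b_\delta=\bar b/c_0+|\delta|\,\zeta .
\]
This function is non-negative, compactly supported, equal to one on $J'$, and positive on $Z$. Let $n_\delta\in\Z^k$ be a nearest lattice point to $(1-c_0)w/\delta$, so that $w-\delta n_\delta\to c_0w$ as $\delta\to0$. Define
\[
V_\delta=\Big(\tilde b\,w+\omega(t)\big(b_\delta(z)(w-\delta n_\delta)-\bar b(z)\,w\big)\Big)\cdot\partial_\theta+\delta\,b_\delta(z)\,\partial_t .
\]
These fields are divergence-free and are supported in a compact subset of $U$ that does not depend on $\delta$. As $\delta\to0$, they converge to $V$ in $C^\infty$. Let $f'$ be the conjugate by $H_1$ of the action of $A$ given by the flow of $V_\delta$. Since $H_1$ does not depend on $\delta$, we have $f'\to f$ in $\mathcal X$. This is (S1).

\smallskip
{\bf Step 3: The perturbed action has the required form.}
The function $\tau=(\tilde b-\omega\bar b)/b_\delta$, taken to be zero for $z\notin Z$, is smooth on $\Sigma$. Indeed, its numerator vanishes for $z\notin Z$, and its denominator is positive near $Z$. Also, $\int_\T\tau(t,z)\,dt=0$ for every $z$. Fix $t_0\in I$ and put
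\[
Q(t,z)=\int_{t_0}^t\Big(\big(\tau(s,z)+\omega(s)-1\big)\frac w\delta-\omega(s)\,n_\delta\Big)\,ds .
\]
The integral over a full period is $-n_\delta\in\Z^k$, so $Q$ defines a smooth map $\Sigma\to\T^k$. Thus
\[
\Theta(\theta,t,z)=(\theta+Q(t,z),t,z)
\]
is a measure-preserving diffeomorphism of $U$. We have
\[
b_\delta w+\delta b_\delta\,\partial_tQ
=\tilde b\,w+\omega\big(b_\delta(w-\delta n_\delta)-\bar b\,w\big),
\]
which says that $\Theta$ carries the field $b_\delta(z)(w\cdot\partial_\theta+\delta\,\partial_t)$ to $V_\delta$. Hence
\[
f'=H'\circ F_{b_\delta,(w,\delta)}\circ H'^{-1},
\qquad\text{where }H'=H_1\circ\Theta .
\]
On $I\times J'$ we have $\tilde b=b_\delta=1$ and $\omega=0$. The integrand defining $Q$ vanishes there, and so $H'=H_1$ on $D$ for every $\delta$.

\smallskip
{\bf Step 4: The eigenfunctions.}
Put $W'=H'(\T^{k+1}\times J')$, and define $\Phi'$ on $W'$ by
\[
\Phi'(H'(\theta,t,z))=r_\delta(\kappa(\theta),t).
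\]
Then $(f',W',\Lambda+\Z\delta,\Phi')\in\mathcal S$. Condition (S2) holds because $\mu(W')$ is the length of $J'$.

Let $p_u$ be the restriction of $q_u$ to $K(w,\delta)$. The set $H'(D)=H_1(D)=H_0(D)$ is contained in $W\cap W'$. The part of $W$ outside it contributes less than $\eps/2$ to each integral in (S3) and (S4). On $D$ we have $H'=H_0\circ h$, and $r_\delta$ tends uniformly to the identity. By Lemma \ref{lem:boxconj}, the contribution of $H'(D)$ is also less than $\eps/2$ once $\delta$ is small. This proves (S3) and (S4), and hence the theorem.
\end{proof}

\begin{remark}
The actions in Theorem \ref{thm:manifold} fix $M\setminus U$ pointwise, so they are not minimal. Minimality cannot be required on every $M$, since every homeomorphism of a closed ball has a fixed point. For flows of rank one the bound $d\ge3$ cannot be lowered, since an area-preserving flow on $S^2$ is Hamiltonian and hence not ergodic.
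\end{remark}

\begin{remark}
Two cases are not settled here. The first is that of arbitrary groups of eigenvalues of infinite rank, since our construction spends one dimension on each independent eigenvalue. The second is that of odometers and Diophantine rotations on surfaces other than the torus, such as the disc.
\end{remark}

\end{document}
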